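# A local law for Mallows permutations beyond mean field, and macroscopic cycles in the Feynman–Kikuchi model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exponential families on permutations of a lattice box or torus in which points move a distance of order $W$. We prove that the finite-dimensional marginals are given, with small relative error, by the entropic optimal transport plan. In dimension $d\ge3$ the bound is uniform in the volume. It follows that the lattice permutation model of Feynman and Kikuchi has macroscopic and infinite cycles at every sufficiently small fixed $\beta$. We also obtain the Poisson–Dirichlet law as $W\to\infty$, and efficient estimation in Mallows models whose parameter grows polynomially. The proof uses concavity properties of the matching polynomial. It needs neither reflection positivity nor translation invariance.

## 1. Introduction

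Let $V$ be the box $\{1,\dots,L\}^d$ or the torus $(\mathbb Z/L\mathbb Z)^d$, and let $n=L^d$. Write $|x-y|$ for the sup distance, $\|x-y\|$ for the Euclidean distance, and $B(x,r)$ for sup-distance balls. A positive matrix $A=(a_{xy})$ defines a law on permutations of $V$:
$$\mathbb P(\pi)=\frac1{\operatorname{per}A}\prod_{x}a_{x\pi(x)} .$$
This is the form of the exponential families of Mukherjee and Tagami [MT]. Scaling rows and columns does not change $\mathbb P$, so by Sinkhorn's theorem we may take $A$ doubly stochastic. It is then the entropic optimal transport plan for the cost $-\log a_{xy}$.

The main example, for $p\ge1$, is
$$\mathbb P_\beta(\pi)\propto e^{-\beta H(\pi)},\qquad H(\pi)=\sum_x\|x-\pi(x)\|^p,\qquad W:=\min(L,\,2\beta^{-1/p}).\tag{1}$$
For $d=1$ and $p=1,2$, these are the Mallows models with Spearman's footrule and Spearman's rho. For $d=3$ and $p=2$, this is the model of Feynman [F] and Kikuchi [Ki] for the $\lambda$-transition in helium.

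### Previous results

**Bounded costs ($W\asymp L$).** Mukherjee found the free energy [M1] and showed that finitely many values of $\pi$ are asymptotically independent [M2]. This *local law* is the main input of [MT], where the pseudo-likelihood estimator is shown to be asymptotically normal. The limit law of the maximum likelihood estimator (MLE) is obtained there only at the origin, and the link with entropic transport is raised as a question. Tripathi [Tr] and Duan, Lyu and Powell [DLP] have since proved Pal's formula for the partition function. The paper [DLP] also proves the central limit theorem for the sufficient statistic. All of these results assume bounded costs.

**$W\ll L$.** Fyodorov and Muirhead [FM] found the size of the displacements for $p=1$. For $d=p=1$, Zhong [Z] proved that the cycle of a given point has expected length of order $\min(W^2,n)$, and that the Poisson–Dirichlet law holds when $W\gg\sqrt n$. Gladkich and Peled [GP] had proved the analogue for Kendall's tau. For a class of one-dimensional models, Drogin and Hernández [DH] showed that cycles are localized at scale $W^3$.

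**Fixed $\beta$, $d\ge3$.** For $p=2$ and large $\beta$ all cycles are finite [GRU]. Infinite cycles at small $\beta$ are a long-standing prediction, supported by simulations [GRU, GLU]. They are known for the exactly solvable model in which the positions are also integrated out [BU, EP].

On the lattice, Taggi [Ta] and Quitmann and Taggi [QT] proved long-range order and macroscopic loops for nearest-neighbour models on tori, using reflection positivity. Klippel, Taggi and Wu [KTW] study more general weights; I have not compared their exact hypotheses with those below. The Gaussian weight fails the usual condition for reflection positivity, since the matrix $(e^{-\beta(i+j-1)^2})_{i,j\le2}$ has negative determinant. For recent results on different models, see [ES, O].

### New results

Call $A$ *admissible*, with constant $K$ and range $W\le L$, if it is positive, symmetric and doubly stochastic, and
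$$K^{-1}W^{-d}\,\mathbf 1\{|x-y|\le W\}\ \le\ a_{xy}\ \le\ KW^{-d}e^{-|x-y|/W}.\tag{2}$$
The model (1) is admissible with $K=K(d,p)$; see Section 4. We assume that, for some $\delta\in(0,1]$,
$$W^2\ge L^{2-d+\delta}.\tag{3}$$
**For $d\ge3$, condition (3) always holds with $\delta=1$.**

For $S,T\subset V$ of equal size, let $M(S,T)$ be the permanent of $A$ with rows $S$ and columns $T$ deleted, divided by $\operatorname{per}A$. For distinct $x_i$ and distinct $y_i$,
$$\mathbb P\big(\pi(x_i)=y_i,\ i\le k\big)=M(\{x_i\},\{y_i\})\prod_i a_{x_iy_i}.$$

**Theorem 1 (local law).** Fix $d,K,\delta,k$ and $\alpha>0$. There are $W_0$ and $C$ such that every admissible $A$ satisfying (3) and $W\ge W_0$ has the following properties.

(a) $|M(S,T)-1|\le CW^{-\delta/4}$ whenever $|S|=|T|\le k$.

(b) $\sum_x W^{-d}e^{-|x-y|/(2W)}\,|M(x,y)-1|\le CW^{\alpha-d}$ for every $y$.

The sets $S$ and $T$ may be arbitrarily far apart, so (a) is also a statement of long-range order. Write $x\sim y$ if $x$ and $y$ lie in the same cycle.

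**Theorem 2 (cycles).** Under the same hypotheses:

(a) $|\mathbb P(x\sim y)-\tfrac12|\le CW^{-\delta/4}$ for all $x\ne y$.

(b) Along any sequence with $d,K,\delta$ fixed and $W\to\infty$, the ranked cycle lengths divided by $n$ converge in law to the Poisson–Dirichlet distribution $\mathrm{PD}(1)$.

For $d\ge3$, $W$ may diverge arbitrarily slowly in (b). For $d=1$, the exponent in (3) is optimal by [Z].

**Corollary 3 (long cycles at fixed $\beta$).** Let $d\ge3$ and $p\ge1$. There is $\beta_0>0$ such that, for every $\beta\in(0,\beta_0]$ and all $L\ge2\beta^{-1/p}$, the cycle of any given point has expected length at least $n/3$ under (1). In every subsequential infinite-volume limit, each point lies on an infinite cycle with probability at least $1/3$.

For the last result, let $\ell_{xy}=\|x-y\|^p$ and let $A(\beta)$ be the Sinkhorn scaling of $(e^{-\beta\ell_{xy}})$. Set
$$\tau(\beta)=\sum_{x,y}a_{xy}(\beta)\ell_{xy},\qquad \mathcal I(\beta)=\min_{\chi\in\mathbb R^V}\sum_{x,y}a_{xy}(\beta)(\ell_{xy}-\chi_x-\chi_y)^2 .$$
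The *Sinkhorn estimator* $\tilde\beta$ solves $\tau(\tilde\beta)=H(\pi)$. Computing it requires no permanent.

**Theorem 4 (inference).** In (1), let $L\to\infty$ and $\beta=\beta_L\ge0$, with $W^d\ge n^{1/2+\delta}$ for a fixed $\delta>0$. Then $\mathcal I=\mathcal I(\beta)\asymp nW^{2p}$, and
$$\frac{H-\tau(\beta)}{\sqrt{\mathcal I}},\qquad \sqrt{\mathcal I}\,(\hat\beta_{\rm MLE}-\beta),\qquad \sqrt{\mathcal I}\,(\tilde\beta-\beta)$$
each converge in law to $N(0,1)$. The family is locally asymptotically normal with information $\mathcal I$, and both estimators are efficient.

In the normalization $\theta=\beta n^p$ of [MT], this covers $0\le\theta\le n^{1-\varepsilon}$ for Spearman's rho and $0\le\theta\le n^{1/2-\varepsilon}$ for the footrule.

We do not prove the exact Poisson–Dirichlet law at fixed $\beta$, and we do not find the sharp threshold in $d=2$.

### Method

We regard $\pi$ as a perfect matching and allow unmatched vertices, with weights $h$. When $h$ is of order one, a certain effective resistance is easy to bound. An exact inequality (Lemma 6) shows that it grows by at most a small power as $h$ decreases.

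To control fluctuations at scale $R$, we add a field only near a ball of radius $R$. This field becomes negligible after $O(\log R)$ halvings. The loss is therefore a small power of $R$, whatever the volume. For $d\ge3$ the resulting bounds are summable over scales, which closes a continuity argument.

## 2. Monomer–dimer inequalities

Consider a finite complete bipartite graph with positive edge weights $a_{uv}$. Call its two sides *rows* and *columns*, and put $\sigma_u=1$ on rows and $\sigma_u=-1$ on columns. For fields $h_u>0$, let
$$Z=\sum_{\text{matchings}}\ \prod_{uv\text{ matched}}a_{uv}\prod_{u\text{ unmatched}}h_u .$$
A superscript denotes deletion of vertices. Thus $Z^u=\partial Z/\partial h_u$, and we set $Z^{uu}=0$. Define
$$m_u=Z^u/Z,\qquad q_u=h_um_u,\qquad z_u=h_u^{\sigma_u},\qquad \psi_u=m_u^{-\sigma_u}.$$
The first lemma is essentially due to Heilmann and Lieb [HL].

**Lemma 5.** Each $\psi_u$ is positive, nondecreasing, concave and homogeneous of degree one as a function of $z$. The polynomial $P(z)=Z\prod_{v\text{ column}}z_v$ is homogeneous, and it has no zeros with all $\operatorname{Im}z_u>0$.

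*Proof.* The identity $Z=h_uZ^u+\sum_va_{uv}Z^{uv}$ gives, for a row $u$ and a column $v$,
$$\psi_u=z_u+\sum_{v'}a_{uv'}\psi^u_{v'},\qquad \frac1{\psi_v}=\frac1{z_v}+\sum_{u'}\frac{a_{u'v}}{\psi^v_{u'}}.\tag{4}$$
Weighted sums and harmonic sums preserve the four properties. They also preserve the upper half-plane. Now induct on the number of vertices. ∎

It follows that $\nu_{uw}=\partial\log\psi_u/\partial\log z_w$ is a stochastic matrix. Differentiation gives
$$\nu_{uw}=\Gamma_{uw}q_w,\qquad \Gamma_{uw}=\sigma_u\sigma_w\Big(1-\frac{Z^{uw}Z}{Z^uZ^w}\Big)\ge0.\tag{5}$$
So $\Gamma$ is symmetric, and $\Gamma_{uw}\le1$ when $u,w$ lie on the same side. Deleting a vertex decreases $m$ on its own side and increases $m$ on the other side.

For a row $u$ and a column $v$, differentiating (4) and keeping only the term $v'=v$ gives $\nu_{uv}\ge m_ua_{uv}h_v(m_v^u)^2$. Hence
$$\Gamma_{uv}\ge a_{uv}m_um_v.\tag{6}$$

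For a vector $f$ on the rows, write $\partial_f=\sum_u f_u\,\partial/\partial h_u$ and
$$Q(f)=-\partial_f^2\log Z=\langle mf,\Gamma\,mf\rangle .$$
For a row $u$ we have $Z=Z^u\psi_u$, and $\log\psi_u$ is concave. For a column $v$ we have $\partial Q(f)/\partial h_v=-\partial_f^2\psi_v\ge0$. Therefore
$$Q\ge Q^u\ge0\ \text{ for every row }u,\qquad Q\text{ is nondecreasing in each column field}.\tag{7}$$
Nonnegativity follows by deleting all the rows. In particular, $\|f\|_\Gamma=\langle f,\Gamma f\rangle^{1/2}$ is a seminorm on vectors supported on the rows.

For any vertex $u$, define $\Psi_u$ and $\kappa_u\ge0$ by
$$\Psi_u=\sum_va_{uv}m_v,\qquad \kappa_u^2=\sum_va_{uv}m_um_v\Gamma_{uv}=\frac{\partial\Psi_u}{\partial h_u}.$$
The recursion for $Z$ then reads
$$q_u+m_u\Psi_u+\kappa_u^2=1.\tag{8}$$
Thus $\kappa_u^2$ is the error in the Sinkhorn equation with fields. The next lemma shows that $\kappa_u$ also controls the *relative* error in the derivatives of that equation.

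**Lemma 6.** Let $u$ be a row and $\kappa=\kappa_u$. For $w\ne u$,
$$(1-\kappa)^2\,\frac{\nu_{uw}}{m_u}\ \le\ \sum_va_{uv}m_v\nu_{vw}\ \le\ (1+\kappa)^2\,\frac{\nu_{uw}}{m_u}.\tag{9}$$
Along any straight line in the variables $z$,
$$\Psi_u''\le(1-\kappa)^2\psi_u''.\tag{10}$$

*Proof.* Let $z'$ denote the variables other than $z_u$. Put
$$Z_0=Z^u,\qquad Z_1=\sum_va_{uv}Z^{uv},\qquad Z_2=\sum_{v\ne v'}a_{uv}a_{uv'}Z^{uvv'}.$$
Let $\varphi=Z_1/Z_0$ and $\rho=(\varphi^2-Z_2/Z_0)^{1/2}$. These are functions of $z'$. By (5) in the graph without $u$, we have $\varphi^2-Z_2/Z_0\ge\sum_v(a_{uv}m_v^u)^2>0$. Writing $\psi=\psi_u$ and $\Psi=\Psi_u$,
$$\psi=h_u+\varphi,\qquad \Psi=\frac{h_uZ_1+Z_2}{h_uZ_0+Z_1}=\varphi-\frac{\rho^2}{\psi},\qquad \kappa=\frac\rho\psi .$$

Replace $u$ by two copies, each with field $t$. The new partition function is
$$t^2Z_0+2tZ_1+Z_2=Z_0\,(t+\varphi-\rho)(t+\varphi+\rho).$$
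By Lemma 5, the associated homogeneous polynomial $P(t,z')$ has no zeros with all variables in the upper half-plane. We draw two conclusions.

*The functions $\varphi\pm\rho$ are nondecreasing.* Otherwise one of them has a negative derivative in some strictly positive direction $e$. At $z'+i\varepsilon e$, the corresponding root $t$ would then have positive imaginary part.

*The function $\varphi-\rho$ is concave.* The polynomial $P$ is hyperbolic in the direction $\mathbf 1$: for every real $y$, the polynomial $s\mapsto P(y+s\mathbf 1)$ has only real roots. By Gårding's theorem [G], the component $\mathcal C$ of $\{P\neq0\}$ containing $\mathbf 1$ is convex. It contains the connected set $\{z'>0,\ t>\rho-\varphi\}$. For fixed $z'>0$, its slice is an interval that omits $\rho-\varphi$. So this set equals $\mathcal C\cap\{z'>0\}$, and is convex.

For $w\neq u$, the derivatives in $z_w$ satisfy $\Psi'=(1+\kappa^2)\psi'-2\kappa\rho'$ and $|\rho'|\le\varphi'=\psi'$. This gives (9). Along a line we have $\rho''\ge\varphi''=\psi''$, so
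$$\Psi''=(1+\kappa^2)\psi''-2\kappa\rho''-2\psi\,(\kappa')^2\le(1-\kappa)^2\psi''.\qquad∎$$

**Lemma 7.** Let $v$ be a column and $a_v=(a_{uv})_u$. Then
$$Q\ge(1-2\kappa_v)\,Q^v,\qquad \kappa_v\le 2\sqrt{Q(a_v)}\,/\,\Psi_v .$$

*Proof.* By Lemma 5 and homogeneity, $Z^v(h+sf)=Z^v(h)\prod_i(1+s\lambda_i)$ with real $\lambda_i$. Hence
$$|\partial_f^3\log Z^v|=2\Big|\sum\lambda_i^3\Big|\le2Q^v(f)^{3/2}.$$
The norm of a symmetric trilinear form on a Euclidean space is attained on the diagonal (Banach; see [NN, Appendix 1]). Apply this to $Q^v+\varepsilon\|\cdot\|_2^2$ and let $\varepsilon\to0$. With $a=a_v$ and $\varphi=\partial_a\log Z^v$, we get
$$|\partial_f^2\varphi|\le2Q^v(f)\sqrt{Q^v(a)}.$$

Now $Z=Z^v(h_v+\varphi)$, so $\Psi_v=\partial_a\log Z=\varphi-m_vQ^v(a)$. Comparison with (8) gives $\kappa_v=m_v\sqrt{Q^v(a)}$. Therefore
$$Q(f)=Q^v(f)-m_v\partial_f^2\varphi+(m_v\partial_f\varphi)^2\ge(1-2\kappa_v)Q^v(f)+(m_v\partial_f\varphi)^2 .$$
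This proves the first claim. For $f=a$ it gives $\sqrt{Q(a)}\ge\kappa_v(1-\kappa_v)/m_v$. The second claim follows because $m_v\Psi_v\le1-\kappa_v^2\le2(1-\kappa_v)$. ∎

## 3. An effective resistance

In the coordinates $\log z$, the function $\log Z$ has gradient $(\sigma_uq_u)_u$ and Hessian $\Delta=\operatorname{diag}(q)(\mathrm{Id}-\nu)$. Thus
$$\langle g,\Delta g\rangle=\tfrac12\sum_{u,w}q_u\nu_{uw}(g_u-g_w)^2 .$$
By (6), the kernel of $\Delta$ consists of the constants.

Let $f$ be supported on the rows, with $\sum f_u=0$. Solve $\Delta g=f$, and set $\gamma=\nu g$ and $\xi=g-\gamma=f/q$. Define the quadratic form
$$\mathcal R(f)=\langle f,\Delta^{-1}f\rangle-\sum_uf_u^2/q_u=\langle f,\gamma\rangle .$$
Let $D_u=-\psi_u''/\psi_u\ge0$, where the derivative is taken at $s=0$ along the line $z_w(1+sg_w)$. Finally, let
$$F_{uw}=(g_w-\gamma_u)^2-\xi_w^2=(\gamma_w-\gamma_u)^2+2\xi_w(\gamma_w-\gamma_u),\qquad Y_u=\sum_w\nu_{uw}F_{uw}.$$
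Since the mean minimizes mean square deviation, for all $u,v$,
$$Y_v\le\sum_w\nu_{vw}F_{uw},\qquad\text{and}\qquad F_{uu}=0.\tag{11}$$

**Lemma 8.** We have
$$\mathcal R(f)=\|f\|_\Gamma^2+\langle\gamma,\Delta\gamma\rangle=\tfrac12\sum_uq_uD_u,\tag{12}$$
$$\frac{\partial\mathcal R(f)}{\partial h_u}=\sigma_um_u\,(Y_u-D_u).\tag{13}$$

*Proof.* We have $\Delta\gamma=f-\Delta\xi=q\,\Gamma f$. Hence $\langle\gamma,\Delta\gamma\rangle=\langle g-\xi,\Delta\gamma\rangle=\langle f,\gamma\rangle-\|f\|_\Gamma^2$.

Let $\nabla_g$ denote the derivative in direction $g$ in the coordinates $\log z$. Then
$$\nabla_g\log\psi_u=\gamma_u,\qquad \nabla_g^2\log\psi_u=(\nu g^2)_u-\gamma_u^2-D_u=:E_u .$$
Since $q_u=(z_u/\psi_u)^{\sigma_u}$ and $\xi$ vanishes on the columns,
$$\nabla_g^2(\sigma_uq_u)=q_u(\xi_u^2-E_u).$$
The sum $\sum\sigma_uq_u$ is the number of rows minus the number of columns, so it is constant. Summing the last display and using $q\nu=q$ gives
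$$\sum q_uD_u=\sum q_u(g_u^2-\gamma_u^2-\xi_u^2)=2\langle f,\gamma\rangle.$$
This proves (12).

Now differentiate in $\log z_u$, keeping $f$ fixed. The derivative of $\langle f,\Delta^{-1}f\rangle$ is $-\nabla_g^2(\sigma_uq_u)$. The derivative of $-\sum f_w^2/q_w$ is
$$\sum_w\xi_w^2\Delta_{wu}=q_u\big(\xi_u^2-(\nu\xi^2)_u\big).$$
Their sum is $q_u(E_u-(\nu\xi^2)_u)=q_u(Y_u-D_u)$, which gives (13). ∎

## 4. An infrared bound

From now on $A$ is admissible and $W\ge8$. In this section $c$, $C$ and $O(\cdot)$ depend only on $d$ and $K$.

**Lemma 9.**

(a) Let $A'$ satisfy (2), and let $s>0$ satisfy $s_x(A's)_x\le2$ and $s_x(1+(A's)_x)\ge\frac12$ for all $x$. Then $c\le s\le C$.

(b) If $\Pi$ is stochastic and $\Pi_{xy}\ge cW^{-d}$ for $|x-y|\le W$, then $\|y\|_\infty\le C\|y+\Pi y\|_\infty$ for every vector $y$.

(c) If $s>0$ and $|s_x(As)_x-1|\le\varepsilon\le\frac12$ for all $x$, then $\|s-1\|_\infty\le C\varepsilon$.

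*Proof.* (a) Summing the first inequality over a ball $B$ of radius $W/2$ gives $(\sum_Bs)^2\le2KW^d|B|$. So $\sum_Bs\le CW^d$. Covering $V$ by such balls gives $A's\le C$. We then get, in turn, $s\ge c$, $A's\ge c$ and $s\le C$.

(b) With $r=y+\Pi y$, we have $2y=2r-\Pi r+(\Pi^2-\Pi)y$. Row $x$ of both $\Pi$ and $\Pi^2$ is at least $c'W^{-d}$ on $B(x,W/2)$. Hence $\|\Pi^2-\Pi\|_{\infty\to\infty}\le2-c''$, and the claim follows.

(c) By (a), $y=\log s$ is bounded. We have $\log(As)=\Pi y$ for the stochastic matrix
$$\Pi_{xw}=\int_0^1\frac{a_{xw}s_w^t}{(As^t)_x}\,dt\ge c\,a_{xw}.$$
Apply (b). ∎

**Admissibility of (1).** If $|\beta'-\beta|\le W^{-p}$, the matrix $A'=(W^{-d}e^{-\beta'\ell_{xy}})$ satisfies (2) with a constant depending only on $d,p$. Its Sinkhorn scaling is $(s_xa'_{xy}s_y)$, where $s_x(A's)_x=1$. By Lemma 9(a), all these matrices $A(\beta')$ are admissible with the same $W$ and $K=K(d,p)$.

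Now take the bipartite graph with rows $x\in V$, columns $\bar y$ for $y\in V$, and weights $a_{xy}$. Let $\eta>0$ be small in terms of $d,K$. A *profile* is a function $b:V\to(0,\infty)$ such that $\log b$ is $(\eta/W)$-Lipschitz. It defines the fields
$$h_x=h_{\bar x}=\eta\,\frac{b_x}{1+b_x}.$$
By symmetry, $m$, $q$, $\Psi$ and $\kappa$ take the same values at $x$ and $\bar x$.

Call $b$ *good* if $\max_u\kappa_u\le\eta$ at every profile $b'\ge b$. At a good profile, (8) and Lemma 9(a) show that $m$ is bounded. Then (8) gives $m_x(Am)_x=1+O(\eta)$, and Lemma 9(c) yields
$$m=1+O(\eta),\qquad\text{in particular }\ \tfrac12\le m\le2.\tag{14}$$

**Proposition 10.** Let $b$ be good and $R\ge W$. If $f$ is supported on the rows in a ball $B(x_0,R)$ and $\sum f=0$, then
$$\|f\|_\Gamma^2\le C_\eta\,R^{C_1\eta}\,(R/W)^2\,\|f\|_2^2 .$$
Here $C_1$ depends only on $d,K$, and $C_\eta$ only on $d,K,\eta$.

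*Proof.* By enlarging $R$, we may assume $R\ge W/\eta$. Let $\omega_x=e^{-|x-x_0|/R}$. Then $b_t=b+t\omega$ is a good profile for every $t\ge0$. Its field has $t$-derivative $\dot h=\eta\omega/(1+b_t)^2$, and
$$\dot h\le\eta\omega,\qquad t\dot h\le2q,\qquad q\ge\tfrac14\eta\min(t,1)\,\omega .\tag{15}$$
Since $\log\dot h$ is $(3\eta/W)$-Lipschitz, (2) gives $\dot h=r\cdot A\dot h$ with $r=1+O(\eta)$.

Let $R'=(2d+2)R\log R$ and $B=B(x_0,R')$. Then $\sum_{x\notin B}\omega_x\le1$, since $R\ge1/\eta$ is large. Define
$$\Lambda(t)=\max\Big\{\mathcal R_t(f):\ f\text{ supported on the rows in }B,\ \sum f=0,\ \sum f^2/\omega=1\Big\}.$$
This function is locally Lipschitz. Wherever it is differentiable, $\Lambda'=\dot{\mathcal R}_t(f)$ for any maximizer $f$. In Steps 1 and 2, $f$ is such a maximizer.

*Step 1: rows and columns cancel.* In (13), write $\dot h_v=r_v\sum_u\dot h_ua_{uv}$ for each column $v$, and apply (11). This gives
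$$\dot{\mathcal R}\ge\sum_{u\text{ row}}\dot h_u\Big\{\Big[\sum_vr_va_{uv}m_vD_v-m_uD_u\Big]+\sum_{w\ne u}\Big[m_u\nu_{uw}-\sum_vr_va_{uv}m_v\nu_{vw}\Big]F_{uw}\Big\}.$$
By (10),
$$\sum_va_{uv}m_vD_v=-\Psi_u''\ge(1-\kappa_u)^2D_u/m_u.$$
With (14), the first bracket is therefore at least $-C\eta D_u$. By (9) and (14), the second bracket is at most $C\eta\,\nu_{uw}$ in absolute value. Hence
$$\dot{\mathcal R}\ge-C\eta\sum_{u\text{ row}}\dot h_u\Big(D_u+\sum_w\nu_{uw}|F_{uw}|\Big).\tag{16}$$

*Step 2: the error is controlled by $\Lambda$.* By (12) and (15),
$$\sum_u\dot h_uD_u\le\frac{4\Lambda}t,\qquad \sum_{u,w}\dot h_u\nu_{uw}(\gamma_w-\gamma_u)^2\le\frac{4\Lambda}t .$$
It remains to bound $X(V)$, where for a set $U$ of rows
$$X(U)=\sum_{u\in U}\sum_{w\in B}\dot h_u\nu_{uw}\,|\xi_w|\,|\gamma_w-\gamma_u| .$$
Cauchy–Schwarz gives
$$X(U)^2\le\frac{4\Lambda}t\sum_{w\in B}\frac{f_w^2}{q_w}\sum_{u\in U}\dot h_u\Gamma_{uw}.$$
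There are three cases.

* If $t\ge1$ and $U=V$, the inner sum is at most $2/t$, and $\sum f^2/q\le4/\eta$. So $X(V)^2\le32\Lambda/(\eta t^2)$.
* If $t\le1$ and $U=V\setminus B$, the inner sum is at most $\eta$, because $\Gamma\le1$ between rows. Also $\sum f^2/q\le4/(\eta t)$. So $X(V\setminus B)^2\le16\Lambda/t^2$.
* If $t\le1$ and $U=B$, we use maximality instead. With $\phi=f/\omega$, the Lagrange condition says that $\gamma-\Lambda\phi$ is constant on the rows in $B$. By symmetry of $\Gamma$ and (15),
$$X(B)\le\eta\Lambda\sum_{u,w\in B}\omega_u\omega_w\Gamma_{uw}|\phi_w|(|\phi_w|+|\phi_u|)\le2\eta\Lambda\sum_{w\in B}\omega_w\phi_w^2\sum_{u\in B}\Gamma_{wu}\omega_u\le\frac{8\Lambda}t .$$

Substituting into (16), we get $\Lambda'\ge-C\eta\,(\Lambda+\eta^{-1})/t$ almost everywhere. Thus
$$t^{C\eta}\,\big(\Lambda(t)+\eta^{-1}\big)\ \text{ is nondecreasing in }t.\tag{17}$$

*Step 3: large field.* At $t_1=R^{2d+2}$ we have $q\ge\eta/4$ on $B$. By (6), for every $g$,
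$$\langle g,\Delta g\rangle\ge c\eta^2W^{-d}\sum_{\substack{x,y\in B\\|x-y|\le W}}(g_x-g_{\bar y})^2\ge c\eta^2\Big(\frac W{R'}\Big)^2\min_{\lambda}\sum_{x\in B}(g_x-\lambda)^2 .$$
To see the second inequality, cut $B$ into a grid of cells with sides between $W/8$ and $W/2$. Let $\bar g_E$ be the average of $g$ over the columns of a cell $E$. By Jensen's inequality, $W^{-d}$ times the double sum controls the sum of $\sum_{x\in E}(g_x-\bar g_{E'})^2$ over equal or adjacent cells $E,E'$. It therefore also controls the sum of $W^d(\bar g_E-\bar g_{E'})^2$. Now apply the nearest-neighbour Poincaré inequality on the grid of cells.

Since $\mathcal R(f)\le\langle f,\Delta^{-1}f\rangle$ and $\omega\le1$, it follows that
$$\Lambda(t_1)\le C\eta^{-2}(R'/W)^2.$$

*Step 4: removing the field.* Let $t_0=R^{-2d}$, and let $f$ be as in the statement, so that $\sum f^2/\omega\le e\|f\|_2^2$. By (12), (17) and Step 3, the claimed bound holds at the profile $b_{t_0}$. The factor $\log^2R$ is absorbed into $C_\eta R^\eta$.

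To pass to $t=0$, we check that $|\partial\Gamma_{uu'}/\partial h_w|\le C$ at good profiles, for rows $u,u'$ and any vertex $w$. If $w$ is a column, (9) gives $\Gamma_{uw}\le m_u\Psi_u(1-\kappa_u)^{-2}\le4$. So $Z^{uw}/Z\le C$ for all $w$. By (5) in the graph without $w$,
$$Z^{uu'w}\le Z^{uw}Z^{u'w}/Z^w\le CZ.$$
Differentiating the formula (5) and using (14) proves the derivative bound.

Consequently each row–row entry of $\Gamma$ changes by at most $Ct_0\sum\omega\le CR^{-d}$ between $t=0$ and $t=t_0$. Since $\|f\|_1^2\le CR^d\|f\|_2^2$, the proposition follows. ∎

## 5. The continuity argument

Assume (3). Without loss of generality $\alpha\le\delta/2$. Fix $\eta$ with $C_1\eta\le\alpha$. From now on constants may also depend on $\alpha,\delta,k$. Put
$$\epsilon_0=W^{-\delta/4},\qquad \epsilon_1=W^{(\alpha-d)/2},\qquad [x,x']=1+|x-x'|/W .$$
Call a probability vector $\mu$ on $V$ *localized at $x$* if
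$$\mu_y\le K'W^{-d}e^{-|x-y|/(2W)}.$$
The estimates below hold for any fixed $K'$, and in every application $K'$ depends only on $d,K$.

**Lemma 11.** At a good profile, if $\mu,\mu'$ are localized at $x,x'$, then
$$\|\mu-\mu'\|_\Gamma\le C\min\big(\epsilon_0,\ \epsilon_1[x,x']\big),\qquad \|\mu\|_\Gamma\le C\epsilon_0+\Big(\sum_{y\in V}q_y\Big)^{-1/2}.$$

*Proof.* Let $U_{x,r}$ be the uniform distribution on $B(x,r)$. Let $\mu_j$ be the restriction of $\mu$ to the shell $(j-1)W\le|y-x|<jW$. The vector $\mu_j-\|\mu_j\|_1U_{x,W}$ has sum zero, support in $B(x,jW)$, and $\ell^2$ norm at most $Ce^{-j/4}W^{-d/2}$. Applying Proposition 10 and summing over $j$ gives $\|\mu-U_{x,W}\|_\Gamma\le C\epsilon_1$.

Let $J\ge0$ be minimal with $2^JW\ge|x-x'|$, so that $2^JW\le2L$. Connect $U_{x,W}$ to $U_{x',W}$ through the measures $U_{x,2^jW}$ and $U_{x',2^jW}$, $j\le J$. Proposition 10 gives
$$\|\mu-\mu'\|_\Gamma\le C\epsilon_1\sum_{j=0}^J2^{j(2+\alpha-d)/2}.$$
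For $d\ge3$ the sum is bounded, and $\epsilon_1\le\epsilon_0$. For $d\le2$ the right side is at most $C\epsilon_1[x,x']$. It is also at most $CW^{-1}L^{(2+\alpha-d)/2}$, which is at most $C\epsilon_0$ by (3).

For the second bound, let $\bar q=q/\sum_Vq$ on the rows. Since $\nu$ is stochastic, $\|\bar q\|_\Gamma^2\le1/\sum_Vq$. Also $\bar q$ is a convex combination of the probability vectors $(a_{xy}q_y/(Aq)_x)_y$. These are localized, because $q_y/q_x\le4e^{\eta|x-y|/W}$ for all $x,y$. So $\|\mu-\bar q\|_\Gamma\le C\epsilon_0$ by the first bound. ∎

For a column $v$, the vector $ma_v/\Psi_v$ is a probability vector localized at $v$, and its $\Gamma$-norm is $\sqrt{Q(a_v)}/\Psi_v$. So Lemmas 7 and 11 show that, at a good profile $b\ge s$ with constant $s\le1$,
$$\frac{\kappa_v}2\le\frac{\sqrt{Q(a_v)}}{\Psi_v}\le C\epsilon_0+\frac2{\sqrt{\eta sn}}.\tag{18}$$

**Proposition 12.** There are constants $N_0,W_0$ such that the constant profile $N_0/n$ is good whenever $W\ge W_0$.

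*Proof.* Let $\bar\kappa(s)$ be the supremum of $\max_u\kappa_u$ over all profiles $b\ge s$. Multiplying a profile by $\lambda$ changes $\log h$ by at most $|\log\lambda|$. Also $\kappa$ is uniformly continuous on compact sets of positive fields. So $\bar\kappa$ is continuous on $(0,1]$.

If $b\ge1$, then $h\ge\eta/2$ and $m\le1/h$. The definition of $\kappa$ and the bound $\sum_v\Gamma_{uv}q_v\le1$ give $\bar\kappa(1)^2\le4K\eta^{-2}W^{-d}$. Thus $\bar\kappa(1)\le\eta/2$ for large $W$.

By (18), we can choose $N_0$ and $W_0$ so that, for $s\in[N_0/n,1]$,
$$\bar\kappa(s)\le\eta\quad\Longrightarrow\quad\bar\kappa(s)\le\eta/2.$$
By continuity, $\bar\kappa(N_0/n)\le\eta/2$. ∎

## 6. Proof of Theorem 1

We may assume $k\ge2$. Use the constant profile $N/n$, where the constant $N\ge N_0$ and then $W_0$ are so large that the right side of (18) is at most $2^{-k-4}$. Let $\mathbf h$ be the vector of row fields. It is constant, and its entries sum to at most $C$.

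We claim that $Q^T\le2^{|T|}Q$ for every set $T$ of at most $k+1$ columns. Suppose this holds for some $T$ with $|T|\le k$, and let $v\notin T$. Since $\Psi_v^T\ge\Psi_v$, Lemma 7 in the graph without $T$ gives $\kappa_v^T\le\frac14$. The same lemma then gives $Q^{T\cup v}\le2Q^T$, which proves the claim.

Next delete a set $S$ of rows with $|S|<|T|$, and let all column fields decrease to zero. The partition function becomes $\operatorname{per}A$ times the following polynomial in the row fields:
$$\Phi(y)=\sum_{S'\subset V\setminus S,\ |S'|=|T|-|S|}M(S\cup S',T)\prod_{u\in S'}y_u .$$
By (7),
$$0\le-\partial_f^2\log\Phi(\mathbf h)\le C\,Q(f).\tag{19}$$

For localized $\mu$, write $\hat\mu=\mu/\langle m,\mu\rangle$. Then $m\hat\mu$ is a localized probability vector. So $Q(\hat\mu)\le1$, and Lemma 11 gives
$$\sqrt{Q(\hat\mu-\hat\mu')}\le C\min\big(\epsilon_0,\ \epsilon_1[x,x']\big).\tag{20}$$

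**Part (a).** Write $\approx$ for equality up to a factor $1+O(\epsilon_0)$. Take $|T|=|S|+1$, so that $\Phi$ is linear and (19) reads $|\Phi(f)|\le C\sqrt{Q(f)}\,\Phi(\mathbf h)$. By (20),
$$|\Phi(\hat a_x)-\Phi(\hat a_{x'})|\le C\epsilon_0\,\Phi(\mathbf h)\qquad\text{for all }x,x'.$$
Since $\sum_x\Psi_x\hat a_x=\mathbf 1$, we have $\Phi(\mathbf h)\le C\max_x\Phi(\hat a_x)$. Hence $\Phi(\hat a_x)\approx\Phi(\hat a_{x'})$.

For $v\in T$, expansion of the permanent along column $v$ gives
$$\Phi(a_v)=\sum_{u\notin S}a_{uv}M(S\cup u,T)=M(S,T\setminus v).\tag{21}$$
So, for $|S|=|T'|=j\le k$, the quantity $M(S,T')\prod_{v\in T'}\Psi_v$ changes by a factor $\approx1$ when one element of $T'$ is replaced. The same holds for rows, since $M$ is symmetric. Hence there are numbers $\lambda_j$ with
$$M(S,T')\approx\lambda_j\prod_{u\in S}\Psi_u^{-1}\prod_{v\in T'}\Psi_v^{-1}.$$

Since $\sum_va_{uv}M(u,v)=1$, the vector $s=\sqrt{\lambda_1}/\Psi$ satisfies $s_x(As)_x\approx1$. Lemma 9(c) gives $s\approx1$. So $M(S,T')\approx\lambda_j'$ for numbers $\lambda'_j$ that do not depend on the sets. Finally, (21) and $a_{uv}\le KW^{-d}$ give $\lambda'_{j-1}\approx\lambda'_j$, and $\lambda_0'=1$. This proves (a).

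**Part (b).** Take $S=\emptyset$ and $T=\{v,v'\}$. Then $\Phi(y)=\frac12G(y,y)$ for a symmetric bilinear form $G$, and $G(\mathbf h,\mathbf h)\le C$ by (a). The form $\tilde Q=-\nabla^2\log\Phi(\mathbf h)$ satisfies
$$\tilde Q(\mathbf h,\mathbf h)=2,\qquad \frac{2G(f,f')}{G(\mathbf h,\mathbf h)}=\tilde Q(f,\mathbf h)\,\tilde Q(f',\mathbf h)-\tilde Q(f,f').$$
By (19) and Cauchy–Schwarz, $|G(f,f')|\le C\sqrt{Q(f)Q(f')}$.

Extend $M(u,v)$ bilinearly to vectors. By (21), $G(\mu,a_v)=M(\mu,v')$ and $G(\mu,a_{v'})=M(\mu,v)$.

Let $\mu,\mu'$ be localized at $x,x'$. Consider the $2\times2$ matrix of values of $G$ on $\{\hat\mu,\hat\mu'\}\times\{\hat a_v,\hat a_{v'}\}$. Subtract one row from the other and one column from the other, and bound the determinant using (20). We obtain
$$|M(\mu,v)M(\mu',v')-M(\mu,v')M(\mu',v)|\le C\epsilon_1^2\,[x,x']\,[v,v'].\tag{22}$$
This is trivially true also for $v=v'$.

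By (a), all these values of $M$ lie in $[\frac12,2]$. Put $r(\mu)=M(\mu,\mu)^{1/2}$ and $s_v=1/r(a_v)$. Averaging (22) over $v$ with law $\mu$ and $v'$ with law $\mu'$ gives
$$M(\mu,\mu')=r(\mu)r(\mu')+O(\epsilon_1^2[x,x']^2).$$
Next take $\mu'=a_v$ in (22), use $M(a_v,v)=1$, and average over $v'$ with law $\mu$. This gives $M(\mu,v)M(a_v,\mu)=r(\mu)^2+O(\epsilon_1^2[x,v]^2)$. Combining the two estimates,
$$M(\mu,v)=r(\mu)\,s_v+O(\epsilon_1^2[x,v]^2).\tag{23}$$

Averaging (23) over $v$ with law $\mu$ gives $r(\mu)=\langle\mu,s\rangle+O(\epsilon_1^2)$. For $\mu=a_x$ this says $s_x(As)_x=1+O(\epsilon_1^2)$. By Lemma 9(c), $s=1+O(\epsilon_1^2)$, and hence $r(\mu)=1+O(\epsilon_1^2)$. So $M(\mu,y)=1+O(\epsilon_1^2)$ for every $\mu$ localized at $y$.

Let $w_x=W^{-d}e^{-|x-y|/(2W)}$. Apply the last estimate to $\mu\propto w$ and to $\mu\propto w\cdot(2+\operatorname{sgn}(M(\cdot,y)-1))$. Subtracting gives (b). ∎

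## 7. Proofs of Theorem 2 and Corollary 3

We use path reversal, as in loop representations of $O(2)$ models (compare [QT]). Let $x,x',y,y'$ be distinct. Each term of $M(\{x,y\},\{x',y'\})$ consists of two disjoint paths from $\{x',y'\}$ to $\{x,y\}$, together with a permutation of the remaining points. Since $A$ is symmetric, reversing a path does not change its weight.

Let $w_1,w_2,w_3$ be the total weights, divided by $\operatorname{per}A$, of such configurations whose paths pair the four points as $xx'|yy'$, $xy'|x'y$ and $xy|x'y'$ respectively. Then
$$\begin{aligned}M(\{x,y\},\{x',y'\})&=w_1+w_2,\\ M(\{x,x'\},\{y,y'\})&=w_2+w_3,\\ M(\{x,y'\},\{x',y\})&=w_1+w_3 .\end{aligned}$$
Theorem 1(a) gives $w_i=\frac12+O(\epsilon_0)$ for each $i$. Moreover,
$$\mathbb P\big(\pi(x)=x',\ \pi(y)=y',\ x\sim y\big)=a_{xx'}a_{yy'}\,w_2 .$$

Fix $x\ne y$. The pairs $(x',y')$ for which the four points are not distinct have total weight $\sum a_{xx'}a_{yy'}=O(W^{-d})$. By Theorem 1(a), they also have total probability $O(W^{-d})$. So, for all $\phi,\phi':V\to[0,1]$,
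$$\mathbb E\big[\phi(\pi(x))\,\phi'(\pi(y))\,\mathbf 1\{x\sim y\}\big]=\tfrac12(A\phi)_x(A\phi')_y+O(\epsilon_0).\tag{24}$$
Taking $\phi=\phi'=1$ proves Theorem 2(a).

For (b), fix a ball $B$ of radius $W/2$ and put $a_*=K^{-1}W^{-d}$. Given $\pi$, mark each $x\in B$ independently with probability $a_*\mathbf 1\{\pi(x)\in B\}/a_{x\pi(x)}$. Let $\mathcal M$ be the marked set.

In the joint law of $(\pi,\mathcal M)$, each marked point contributes the weight $a_*$, whatever its image in $B$. So, given $\mathcal M$ and the values of $\pi$ off $\mathcal M$, the restriction of $\pi$ to $\mathcal M$ is a uniform bijection onto the remaining images. The first-return map of $\pi$ to $\mathcal M$ is therefore a uniform permutation of $\mathcal M$. Its cycles are the nonempty sets $\mathcal C\cap\mathcal M$, where $\mathcal C$ ranges over the cycles of $\pi$.

Let $N_*=a_*|B|^2\asymp W^d$. By Theorem 1(a), the first two moments of $|\mathcal M|/N_*$ tend to $1$. By the classical result for uniform permutations [ABT], the ranked values of $|\mathcal C\cap\mathcal M|/N_*$ converge to $\mathrm{PD}(1)$.

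Finally, expand the square below as a sum over pairs of points in a common cycle. The diagonal terms contribute $O(W^{-d})$, and (24) gives
$$\mathbb E\sum_{\mathcal C}\Big(\frac{|\mathcal C\cap\mathcal M|}{N_*}-\frac{|\mathcal C|}n\Big)^2=\tfrac12-2\cdot\tfrac12+\tfrac12+O(\epsilon_0)=O(\epsilon_0).$$
Ranking is a contraction in $\ell^2$, so (b) follows. ∎

*Proof of Corollary 3.* Take $\delta=1$. Choose $\beta_0$ so small that Theorem 2(a) applies and gives $\mathbb P(x\sim y)\ge\frac13$. Summing over $y$ proves the first claim. It follows that the cycle of $x$ is longer than $r$ with probability at least $\frac13-\frac rn$.

Centre the boxes at the origin. The bound $\mathbb P(\pi(x)=y)\le2a_{xy}$ makes $\pi(x)$ and $\pi^{-1}(x)$ tight as $L\to\infty$. So subsequential limits in the product topology exist and are permutations of $\mathbb Z^d$. The event that the cycle of $x$ has length at most $r$ is open, so its limiting probability is at most $\frac23$. Let $r\to\infty$. ∎

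## 8. Proof of Theorem 4

The hypothesis gives $W^2\ge L^{1+2\delta}$, so (3) holds. Put $f_{xy}=\ell_{xy}/W^p$ and $\bar H=H/W^p$. Consider the parameters $\beta+sW^{-p}$ with $|s|\le1$. By Section 4, their Sinkhorn matrices $A_s$ are admissible with the same $K$ and $W$. Let $\bar\tau(s)=\sum a_{xy}(s)f_{xy}$.

By the implicit function theorem, $\frac{d}{ds}a_{xy}=-a_{xy}\tilde f_{xy}$. Here $\tilde f_{xy}=f_{xy}-\chi_x-\chi_y$, and $\chi$ is determined by $\sum_ya_{xy}\tilde f_{xy}=0$, that is,
$$(\chi+A_s\chi)_x=\sum_ya_{xy}f_{xy}.$$
Lemma 9(b) gives $\|\chi\|_\infty\le C$. Since $\tilde f$ is orthogonal to all functions of the form $\chi'_x+\chi'_y$,
$$-\bar\tau'(s)=\sum a_{xy}\tilde f_{xy}^2=:J(s)\le Cn,\qquad J'(s)=-\sum a_{xy}\tilde f_{xy}^3=O(n),\qquad \mathcal I=W^{2p}J(0).$$

We also have $J\ge cn$. Take two cubes $E,E'$ of side $\varepsilon W$ at distance about $W/3$, where $\varepsilon$ is a small constant. For $x,y\in E$ and $x',y'\in E'$,
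$$\tilde f_{xy'}+\tilde f_{x'y}-\tilde f_{xy}-\tilde f_{x'y'}=f_{xy'}+f_{x'y}-f_{xy}-f_{x'y'}\ge c .$$
Squaring and averaging shows that $(E\cup E')^2$ contributes at least $cW^d$ to $J$. There are at least $cn/W^d$ disjoint such pairs of cubes.

Theorem 1(b) with $\alpha=\delta/2$ gives, uniformly in $|s|\le1$,
$$\mathbb E_s\bar H=\sum a_{xy}f_{xy}M(x,y)=\bar\tau(s)+O(nW^{\alpha-d})=\bar\tau(s)+o(\sqrt n).$$
Write $J=J(0)$. For $s=u/\sqrt J$, uniformly for bounded $u$, it follows that
$$\mathbb E_s\bar H\quad\text{and}\quad\bar\tau(s)\quad\text{both equal}\quad\bar\tau(0)-u\sqrt J+o(\sqrt J).\tag{25}$$

Let $X=(H-\tau(\beta))/\sqrt{\mathcal I}=(\bar H-\bar\tau(0))/\sqrt J$. The derivative in $s$ of the log partition function is $-\mathbb E_s\bar H$. Integrating (25) gives $\log\mathbb E_\beta e^{-uX}\to u^2/2$ for every real $u$. Hence $X$ converges in law to $N(0,1)$, and
$$\log\frac{d\mathbb P_{\beta+u/\sqrt{\mathcal I}}}{d\mathbb P_\beta}=-uX-\frac{u^2}2+o(1).$$
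This is local asymptotic normality.

The two estimators equate $\bar H$ with the continuous, strictly decreasing functions $\mathbb E_s\bar H$ and $\bar\tau(s)$, respectively. By (25) and the tightness of $X$, both exist with probability tending to one, and both equal $\beta-(X+o_P(1))/\sqrt{\mathcal I}$. This gives their asymptotic normality and efficiency. ∎
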